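# Products of three infinite sets in dense subsets of amenable groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every infinite amenable group, every set of positive two-sided density contains a product $BCD$ of three infinite sets. This answers a question of Kra, Moreira, Richter and Robertson. We also determine the countable groups in which one-sided density suffices.

## 1. Introduction

Let $G$ be an infinite amenable group, and let $A\subseteq G$ have positive upper density along a two-sided Følner sequence. Must $A$ contain a product $B_1\cdots B_k$ of infinite sets? The answer was known to be yes in the following cases.

- $k=2$ and $G$ countable: Moreira, Richter and Robertson [MRR, Theorem 1.3], following partial results in [DGJ+].
- $G=\mathbb Z$ and all $k$: Kra, Moreira, Richter and Robertson [KMRR1].
- $G$ countable abelian and all $k$: Li and Su [LS], and independently Ackelsberg, Jamneshan and Shalom [AJS].

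Question 5.19 of [KMRR2] asks for which countable amenable groups the case $k=3$ holds. It is recorded as open in [AJS] (November 2026), as is the problem for one-sided Følner sequences (see [KMRR2, Question 5.20]). We show that the case $k=3$ holds in all amenable groups, countable or not.

**Theorem 1.** *Let $G$ be an infinite group with a two-sided invariant mean $m$. If $m(A)>0$, then $BCD\subseteq A$ for some infinite sets $B,C,D\subseteq G$.*

A set of positive upper density along a two-sided Følner sequence satisfies the hypothesis: take an ultralimit of the averages.

The next theorem uses the one-sided notions of [DL]. Banach density is defined by left Følner sets, and a set is *thick* if it contains a right translate of every finite set. The *FC-centre* is the subgroup of elements with finitely many conjugates.

**Theorem 2.** *For a countably infinite amenable group $G$, the following are equivalent.*

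1. *Every set of positive Banach density contains a product of three infinite sets.*
2. *Every thick set contains a product of two infinite sets.*
3. *The FC-centre has finite index in $G$.*

Thus the one-sided statement fails for every $k\ge2$ in the Heisenberg group. We do not settle the two-sided problem for $k\ge4$.

**Method.** Di Nasso and Lupini [DL, Lemmas 2.3–2.4] average over two nested Følner approximations, the inner one almost invariant under every element of the outer one. The inner variable absorbs the outer one, and averaging produces a good translate without any countability assumption. We use this idea in the form of iterated means. It supplies our probability spaces and selects each new element of $B$, $C$ and $D$.

The new difficulty is that an infinite product set needs all orders of nesting at once, and iterated means do not commute. We identify functions on which they do commute and glue the different orders along those functions. The final greedy construction is modelled on the Erdős cubes of [KMRR1].

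## 2. Conventions

Write $\mathsf M_g$ for the mean $m$ in the variable $g$. Means of bounded Hilbert-space-valued functions are taken weakly. Finite sets have mean zero.

A *space* is a probability space modulo null sets, with no separability assumption. A *factor* is a sub-$\sigma$-algebra, and $\phi\in\mathcal F$ means that $\phi$ is bounded and $\mathcal F$-measurable. Groups act by integral-preserving automorphisms of $L^\infty$, although we use point notation such as $\phi(gy)$. A *bi-system* is a space with commuting left and right actions of $G$. Two spaces with a common factor $\mathcal F$ have a relative product, in which
$$\int\phi_1\phi_2=\int\mathbb E(\phi_1|\mathcal F)\,\mathbb E(\phi_2|\mathcal F).$$

A *family* on a space $Y$ is a bounded map $g\mapsto\phi_g\in L^\infty(Y)$. The algebra of families, with integral $\mathsf M_g\int\phi_g$, generates a space $G\otimes Y$. Families are dense in $L^2(G\otimes Y)$, and the constant families form a copy of $Y$. If $\mathcal F$ is a factor of $Y$, conditional expectation onto $G\otimes\mathcal F$ is computed term by term.

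We use four standard facts.

**(F1)** For a unitary representation $\pi$, both $\mathsf M_g\pi_g\xi$ and $\mathsf M_g\pi_{g^{-1}}\xi$ equal the projection of $\xi$ onto the invariant vectors.

**(F2)** Call $\xi$ *weakly mixing* if it is orthogonal to every finite-dimensional subrepresentation. Then $\xi\otimes\zeta$ is orthogonal to the invariant vectors of any tensor product. In particular, $\mathsf M_g|\langle\pi_g\xi,\zeta\rangle|^2=0$.

**(F3)** $\mathbb E(1_E|\mathcal F)>0$ almost everywhere on $E$.

**(F4)** Suppose $\mathcal F_0\subseteq\mathcal F$ and $\mathcal F_0\subseteq\mathcal G_0\subseteq\mathcal G$. If $\mathbb E(\phi|\mathcal F)\in\mathcal F_0$ for all $\phi\in\mathcal G$, then $\mathbb E(\phi|\mathcal F\vee\mathcal G_0)=\mathbb E(\phi|\mathcal G_0)$ for all $\phi\in\mathcal G$.

Let $X$ be the bi-system generated by $(\ell^\infty(G),m)$. Let $\mathcal L$ and $\mathcal R$ be its factors of left-invariant and right-invariant sets. Let $K$ be the factor generated by the entries of finite-dimensional unitary representations. This is the Bohr compactification with Haar measure. By (F1), $K$ is independent of $\mathcal L$ and is independent of $\mathcal R$. By (F2), every matrix coefficient of a unitary representation is $K$-measurable as an element of $L^2(X)$.

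For an irreducible unitary representation $\sigma$ of finite dimension $n_\sigma$, put
$$\hat u(\sigma)=\mathbb E(u\sigma^*|\mathcal R),\qquad \|\hat u(\sigma)\|^2=\int\|\hat u(\sigma)\|_{\rm HS}^2 .$$
The Peter–Weyl theorem gives an orthogonal expansion
$$\mathbb E(u|\mathcal R\vee K)=\sum_\sigma n_\sigma\operatorname{tr}(\hat u(\sigma)\sigma),\tag{1}$$
whose terms have squared norms $n_\sigma\|\hat u(\sigma)\|^2$.

If a row vector $e$ of functions satisfies $e(xg)=e(x)\sigma(g)$, then $e\sigma^*$ is right-invariant. Hence every function orthogonal to $L^2(\mathcal R\vee K)$ is weakly mixing for the right action.

## 3. Two exchange lemmas

Let $\mathcal O$ be the linear span of the functions
$$o(b,g)=\int_Y\xi_b(y)\,\zeta_g(y)\,H(byg)\,dy,\tag{2}$$
where $Y$ is any bi-system, $\xi,\zeta$ are families on $Y$, and $H\in L^\infty(Y)$. Taking products of bi-systems shows that $\mathcal O$ is a $*$-algebra. It contains every bounded function of $b$ alone or of $g$ alone.

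**Lemma 3.** *For $o\in\mathcal O$ we have $\mathsf M_b\mathsf M_g\,o=\mathsf M_g\mathsf M_b\,o$.*

*Proof.* We use the extension technique of Austin [A] and Host [H]. Take $o$ as in (2), with $|\xi|,|\zeta|\le1$. For a bi-system $Z$, let $\mathcal J(Z)$ be the join of its left-invariant and right-invariant factors.

Choose an extension $Z$ of $Y$ for which $\|\mathbb E(H|\mathcal J(Z))\|_2^2$ is within $\varepsilon^2$ of its supremum over all extensions. Put $H_1=\mathbb E(H|\mathcal J(Z))$ and $H_2=H-H_1$. Then $\|\mathbb E(H_2|\mathcal J(Z'))\|_2\le\varepsilon$ in every extension $Z'$ of $Z$.

Take $Z'=G\otimes(G\otimes Z)$, with the indices $b,g$ nested in either order and with action $s(b,g,z)t=(sb,gt,z)$. The map $(b,g,z)\mapsto bzg$ makes $Z'$ an extension of $Z$. On $Z'$, the function $\xi_b(z)$ is right-invariant and $\zeta_g(z)$ is left-invariant. So $H_2$ contributes at most $\varepsilon$ to either iterated mean.

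The function $H_1$ is an $L^2$-limit of sums of products $H_LH_R$, with $H_L$ left-invariant and $H_R$ right-invariant. Since $(H_LH_R)(bzg)=H_L(zg)H_R(bz)$, such a product turns (2) into $\int\xi'_b\zeta'_g$ for new families $\xi',\zeta'$. Both iterated means of this equal $\int(\mathsf M_b\xi'_b)(\mathsf M_g\zeta'_g)$. Let $\varepsilon\to0$. ∎

Now let $Y$ be a space with a left action. A *forward coefficient* over $Y$ is a family
$$\alpha_b=\mathbb E(\phi\cdot(\psi\circ b)\,|\,Y),$$
where $\phi,\psi$ are bounded functions on some equivariant extension of $Y$. A *backward coefficient* is a family $\beta_g=\mathbb E(\phi'\cdot(\psi'\circ g^{-1})|Y)$.

Relative products show that each class is closed under multiplication. They also give, on a common extension $Z$,
$$\alpha_b\beta_g=\mathbb E(\Phi\cdot(\Psi_{bg}\circ b)\,|\,Y),\qquad \Phi=\phi\phi',\quad \Psi_k=\psi\cdot(\psi'\circ k^{-1}).\tag{3}$$

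**Lemma 4.** *Given such $\alpha$ and $\beta$, there is a backward coefficient $\gamma$ with the following property. For every family $w$ on $Y$, both iterated means of $\int\alpha_b\beta_g\,(w_{bg}\circ b)$ equal $\mathsf M_k\int\gamma_kw_k$.*

*Proof.* Let $Q$ be the projection onto the invariant functions on $Z$. Put $\Xi_k=\Psi_kw_k$, so that the integral is $\int\Phi\cdot(\Xi_{bg}\circ b)$. Substitute $k=bg$ in the inner mean. The two iterated means become
$$\mathsf M_b\mathsf M_k\int(\Phi\circ b^{-1})\,\Xi_k\qquad\text{and}\qquad \mathsf M_g\mathsf M_k\int(\Phi\circ g)\,(\Xi_k\circ k).$$
By (F1), both equal $\mathsf M_k\int (Q\Phi)\,\Xi_k$. Take $\gamma_k=\mathbb E((Q\Phi)\Psi_k|Y)$. ∎

## 4. A space of pairs

Let $P$ be a copy of $X$ with the trivial action. It carries the variable $b$. Put
$$X_-=G\otimes X\quad(\text{index }b),\qquad X_+=G\otimes P\quad(\text{index }g).$$
Both are generated by $\ell^\infty(G^2)$, with integrals $\mathsf M_b\mathsf M_g$ and $\mathsf M_g\mathsf M_b$ respectively. Write $\phi^\pm$ for the two images of a function $\phi(b,g)$. Translation of $g$ makes $X_\pm$ into bi-systems. Each contains $P$ (functions of $b$) and $X$ (functions of $g$).

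Call a collection of representations $\sigma_b:G\to U(n)$, $b\in G$, *regular* if each entry of $(b,g)\mapsto\sigma_b(g)$ lies in $\mathcal O$. Let $\mathcal A_0$ consist of the functions
$$a_b(g)=\operatorname{tr}(T_b\sigma_b(g)),$$
with $(\sigma_b)$ regular and $(T_b)$ a bounded collection of matrices.

Regularity is preserved by direct sums, tensor products and complex conjugation. So $\mathcal A_0\subseteq\mathcal O$ is a $*$-algebra, invariant under translations of $g$. Let $\mathcal A$ be the factor it generates, and put $\mathcal K=G\otimes K\subseteq X_-$. Constant collections are regular, so
$$P\vee K\subseteq\mathcal A\subseteq\mathcal K .$$

By Lemma 3, $\mathcal A\vee X$ is a common factor of $X_-$ and $X_+$. Define the bi-system
$$\Omega=X_-\times_{\mathcal A\vee X}X_+ .$$

**Proposition 5.** *If $m(A)>0$ and $f(b,g)=1_A(bg)$, then $\int_\Omega f^-f^+>0$.*

*Proof.* It suffices to find any space containing $X_-$ and $X_+$ in which $o^-=o^+$ for all $o\in\mathcal O$ and $\int f^-f^+>0$. Indeed, (F3) then shows that the conditional expectations of $f^-$ and $f^+$ onto $\mathcal A\vee X$ are both positive on a set of positive measure.

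For each function of the form (2), choose a bi-system representing it. Let $Y$ be the product of infinitely many copies of each. The bounded maps $G^2\to L^\infty(Y)$, with integrals $\mathsf M_b\mathsf M_g\int$ and $\mathsf M_g\mathsf M_b\int$, generate spaces $Y_-\supseteq X_-$ and $Y_+\supseteq X_+$. Write $\mathbb E_\pm$ for conditional expectations in these spaces.

Give $Y$ the conjugation action $b\cdot y=byb^{-1}$. Consider the factors generated by the following functions.

- $\mathcal X_1$: all families $\xi_b(y)$. Its subfactor $\mathcal M_1$: the forward coefficients for conjugation.
- $\mathcal X_2$: all families $\zeta_g(y)$. Its subfactor $\mathcal M_2$: the backward coefficients for conjugation.
- $\mathcal E$: all functions $w_{bg}(b\cdot y)$, with $w$ a family.
- $\mathcal H$: all functions $H(byg)$.

We have $f\in\mathcal E$. Also $\mathcal H\subseteq\mathcal E$, because $byg=(b\cdot y)bg$. The two integrals agree on $\mathcal D=\mathcal X_1\vee\mathcal X_2\vee\mathcal H$ by Lemma 3, and on $\mathcal M_1\vee\mathcal M_2\vee\mathcal E$ by Lemma 4.

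Work in $Y_-\times_{\mathcal D}Y_+$. Averaging the integrand of (2) over $N$ independent copies gives an element of $\mathcal D$. It is within $O(N^{-1/2})$ of $o(b,g)$ in $L^2(Y)$, uniformly in $b,g$. Thus $o^-=o^+$.

Let $e=w_{bg}(b\cdot y)$. Give $G\otimes Y$ the action $s(g,y)=(sg,s\cdot y)$. Then
$$\mathbb E_-(\zeta e|\mathcal X_1)_b=\mathbb E(\zeta\cdot(w\circ b)|Y),$$
which is a forward coefficient. Next give $G\otimes Y$ the action $s(b,y)=(bs^{-1},s\cdot y)$, and put $w'_k(y)=w_k(k\cdot y)$. Then
$$\mathbb E_+(\xi e|\mathcal X_2)_g=\mathbb E(\xi\cdot(w'\circ g^{-1})|Y),$$
which is a backward coefficient.

Put $\mathcal N=\mathcal M_1\vee\mathcal M_2\vee\mathcal H$. By (F4), the last two displays give
$$\mathbb E_-(f|\mathcal X_1\vee\mathcal N)=\mathbb E_-(f|\mathcal N),\qquad \mathbb E_+(f|\mathcal D)\in\mathcal X_1\vee\mathcal N .$$
Since the integrals agree on $\mathcal M_1\vee\mathcal M_2\vee\mathcal E$, we also have $\mathbb E_-(f|\mathcal N)=\mathbb E_+(f|\mathcal N)$. Therefore
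$$\int f^-f^+=\int_{Y_-}f\,\mathbb E_+(f|\mathcal D)=\int\mathbb E_-(f|\mathcal N)\,\mathbb E_+(f|\mathcal N)\ge m(A)^2.\qquad∎$$

## 5. Splitting the second variable

The action on $P$ is trivial, so forward and backward coefficients over $P$ are the same families. Call them *coefficients*, and let $\mathcal M\subseteq X_+$ be the factor they generate.

**Lemma 6.** *We have $\mathcal A\subseteq\mathcal M$. In $\Omega$, every $\alpha\in\mathcal M$ satisfies $\mathbb E(\alpha|X_-)\in\mathcal A$.*

*Proof.* The identity $\sigma_b(g)=\int\sigma_b(gx)\sigma_b(x)^*\,dx$ writes each entry of a regular collection as a sum of coefficients, using the extension $X_-$ of $P$. Hence $\mathcal A\subseteq\mathcal M$.

For a coefficient $\alpha$, the function $\mathbb E(\alpha|X)$ is the matrix coefficient $g\mapsto\int_P\alpha_g$, so it is $K$-measurable. By density, this holds for all $\alpha\in\mathcal M$. Now (F4) gives
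$$\mathbb E(\alpha|X_-)=\mathbb E(\alpha|\mathcal A\vee X)=\mathbb E(\alpha|\mathcal A).\qquad∎$$

We now split $g=cd$ in both orders of nesting. Let $\Omega^<$ and $\Omega^>$ be copies of $G\otimes\Omega$, with indices $c$ and $d$ respectively. Each contains three embedded spaces, corresponding to $c$, $d$ and $cd$:

| | $u^{(1)}$ | $v^{(2)}$ | $w^{(3)}$ |
|---|---|---|---|
| $\Omega^<$ | $u_c$, for $u\in X_+$ | $v(\omega)$, for $v\in\Omega$ | $w(c\omega)$, for $w\in\Omega$ |
| $\Omega^>$ | $u(\omega)$, for $u\in\Omega$ | $v_d$, for $v\in X_+$ | $w(\omega d)$, for $w\in\Omega$ |

Let $T^<(u,v,w)$ and $T^>(u,v,w)$ be the integrals of $u^{(1)}v^{(2)}w^{(3)}$ over these two spaces. For coefficients $\alpha,\beta$, there is a coefficient $\gamma$ such that
$$T^<(\alpha,\beta,w)=T^>(\alpha,\beta,w)=\int_\Omega\gamma w\qquad\text{for all }w\in\Omega.\tag{4}$$
To see this, replace $w$ by $\mathbb E(w|X_+)$, approximate by families, and apply Lemma 4.

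So $\mathcal M^{(1)}\vee\mathcal M^{(2)}\vee\Omega^{(3)}$ is a common factor of $\Omega^<$ and $\Omega^>$. We take their relative product over the smaller factor
$$\mathcal C=\mathcal M^{(1)}\vee\mathcal M^{(2)}\vee\mathcal K^{(3)}.$$
This gives a coupling $\nu$ of four copies of $\Omega$, in which $u\otimes v\otimes w\otimes w'$ has integral
$$\nu(u,v,w,w')=\int\mathbb E^<(v^{(2)}w^{(3)}|\mathcal C)\;\mathbb E^>(u^{(1)}w'^{(3)}|\mathcal C).$$
The four copies of $P$ coincide under $\nu$.

The families $c\mapsto\mathbb E(v(\omega)w(c\omega)|P)$ and $d\mapsto\mathbb E(u(\omega)w(\omega d)|P)$ are coefficients. Hence
$$T^<(u,v,w)=\nu(\mathbb E(u|\mathcal M),v,w,1),\qquad T^>(u,v,w)=\nu(u,\mathbb E(v|\mathcal M),1,w).\tag{5}$$
By (4), the two conditional expectations of $w^{(3)}$ onto $\mathcal C$ are equal. So for real $w$,
$$\nu(1,1,w,w)\ge\Big(\int w\Big)^2.\tag{6}$$

**Lemma 7.** *Let $a\in\mathcal A_0$. Let $\eta,v,w,w'$ be families in $X_-$, with $\eta_b\in\mathcal R$ for all $b$.*

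*(i) If $u_0\in X$ is orthogonal to $L^2(\mathcal R\vee K)$, then $\nu(u_0\eta a,v,w,w')=0$.*

*(ii) We have $\nu(\eta a,v,w,w')=\mathsf M_c\mathsf M_b\,J(b,c)$, where*
$$J(b,c)=a_b(c)\int_Xv_b(x)\,p_b(cx)\,dx,\qquad p_b=w_b\,\mathbb E(\eta_bw'_b|K).$$

*Proof.* Since $\eta$ is right-invariant, $\eta^{(1)}=\eta^{(3)}$ in $\Omega^>$.

(i) By this observation and $\mathcal A\subseteq\mathcal M$, it suffices to prove $T^>(u_0\alpha,\beta,h)=0$ for coefficients $\alpha,\beta$ and $h\in\Omega$. As in (4), we may assume that $h$ is a family on $P$. Apply (3) and substitute $k=cd$:
$$T^>(u_0\alpha,\beta,h)=\mathsf M_d\int_{G\otimes Z}u_0(kd^{-1})\,\Phi(dz)\cdot\Psi_k(kz)\,h_k(z).$$
This holds first for $u_0\in\ell^\infty(G)$, and then for all $u_0\in X$ by continuity. Our $u_0$ is weakly mixing, so (F1) and (F2) give $\mathsf M_d\,u_0(kd^{-1})\Phi(dz)=0$.

(ii) Let $h\in X_-$ satisfy $\mathbb E(h|\mathcal K)=0$, and let $\kappa\in\mathcal K$. By (4) and Lemma 6,
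$$T^>(\alpha,\beta,h\kappa)=\int\mathbb E(\gamma|X_-)\,h\kappa=0.$$
Hence $\mathbb E^>(h^{(3)}|\mathcal C)=\mathbb E(h|\mathcal K)^{(3)}$ for every $h\in X_-$. Taking $h=\eta w'$ gives
$$\nu(\eta a,v,w,w')=T^<(a,v,p)=\mathsf M_c\mathsf M_bJ(b,c).\qquad∎$$

## 6. Moving $b$ to the outermost position

In this section, families belong to $X_-$ and are indexed by $b$. Using the restriction of $\nu$ to the four copies of $X$, define
$$\lambda(u,v,w,w')=\mathsf M_b\,\nu(u_b,v_b,w_b,w'_b).$$
This is a coupling of four copies of $X_-$. Like $\nu$, it is $L^2$-continuous in each argument when the others are bounded.

Fix $b$ and apply Lemma 7 to constant families. Part (i) then holds for $\lambda$ as well. For $a_b=\operatorname{tr}(T_b\sigma_b)$, part (ii) gives
$$\nu(\eta_ba_b,v_b,w_b,w'_b)=\mathsf M_cJ(b,c)=\int v_bq_b,\qquad q_b=\operatorname{tr}\big(T_b\,\mathbb E(p_b\sigma_b|\mathcal L)\,\sigma_b^*\big).\tag{7}$$
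The second equality uses $\sigma_b(c)=\sigma_b(cx)\sigma_b(x)^*$ and (F1).

**Lemma 8.** *For $u,v,w,w'\in X$ with $|w|,|w'|\le1$,*
$$|\nu(u,v,w,w')|\le\|v\|_2\,\sup_\sigma\|\hat u(\sigma)\|.$$

*Proof.* By Lemma 7(i), (7) and approximation, we may assume that
$$u=\sum_i\eta_ia_i,\qquad v=\sum_j\theta_ja'_j$$
are finite sums of the following kind. The $\eta_i\in\mathcal R$ are orthonormal, the $\theta_j\in\mathcal L$ are orthonormal, and $a_i,a'_j$ are linear combinations of entries of finite-dimensional unitary representations. Then (7) gives
$$\nu(u,v,w,w')=\sum_{i,j}\int_K(a_i*a'_j)\;\mathbb E(\eta_iw'|K)\;\mathbb E(\theta_jw|K),$$
where $*$ is convolution on $K$.

Since $K$ is independent of each of $\mathcal R$ and $\mathcal L$, the conditional Bessel inequality gives $\sum_i|\mathbb E(\eta_iw'|K)|^2\le1$ and $\sum_j|\mathbb E(\theta_jw|K)|^2\le1$. By Cauchy–Schwarz and Plancherel,
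$$|\nu(u,v,w,w')|^2\le\sum_{i,j}\|a_i*a'_j\|_2^2\le\sum_\sigma n_\sigma\Big(\sum_i\|\hat a_i(\sigma)\|^2\Big)\Big(\sum_j\|\hat a'_j(\sigma)\|^2\Big).$$
Finally, $\sum_i\|\hat a_i(\sigma)\|^2=\|\hat u(\sigma)\|^2$ and $\sum_{\sigma,j}n_\sigma\|\hat a'_j(\sigma)\|^2=\|v\|_2^2$. ∎

Define two factors of $X_-$:
$$\mathcal S_R=X\vee\mathcal A\vee(G\otimes\mathcal R),\qquad \mathcal S_L=X\vee\mathcal A\vee(G\otimes\mathcal L).$$
Let $\mathcal U$ be the linear span of the families
$$r_b(x)=h(bx)\,u_0(x)\,\eta_b(x)\,a_b(x),\qquad h,u_0\in X,\quad\eta_b\in\mathcal R,\quad a\in\mathcal A_0.\tag{8}$$
Those with $h=1$ span a dense subspace of $L^2(\mathcal S_R)$.

The next lemma shows that the large Fourier coefficients of such families occur at regular collections.

**Lemma 9.** *Let $r\in\mathcal U$ and $\varepsilon>0$. In the expansion (1) for $r_b$, let $r'_b$ be the sum of the terms with $\|\hat r_b(\sigma)\|>\varepsilon$. Then $r'$ is a bounded family in $\mathcal S_R$.*

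*Proof.* For each $b$, the dimensions of the selected representations sum to at most $\varepsilon^{-2}\sup_b\|r_b\|_2^2$. List them, and sort by position in the list and by dimension. This writes $r'$ as a finite sum of families $1_S(b)\,n\operatorname{tr}(N_b\sigma_b)$. Here $S\subseteq G$ and $n$ are fixed, and for $b\in S$ the representation $\sigma_b$ is irreducible of dimension $n$, with $N_b=\hat r_b(\sigma_b)$ and $\|N_b\|>\varepsilon$.

Put $\sigma_b\equiv I_n$ for $b\notin S$. The entries of $N_b$ are right-invariant and uniformly bounded, so it suffices to show that $(\sigma_b)$ is regular.

Fix $b\in S$. Since $\sigma_b(s)^*=\sigma_b(xgs)^*\sigma_b(x)\sigma_b(g)$, fact (F1) gives
$$\mathsf M_s\,r_b(xgs)\,\sigma_b(s)^*=N_b(x)\,\sigma_b(x)\,\sigma_b(g).$$
Schur's lemma and the independence of $K$ and $\mathcal R$ give $\int\sigma_b^*N_b^*N_b\sigma_b=n^{-1}\|N_b\|^2I_n$. Therefore
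$$\sigma_b(g)=\frac n{\|N_b\|^2}\;\mathsf M_s\int r_b(xgs)\,\sigma_b(x)^*N_b(x)^*\sigma_b(s)^*\,dx.\tag{9}$$

A summand of $r$ of the form (8), with $a_b=\operatorname{tr}(T_b\tau_b)$, takes at $xgs$ the value
$$h(bxgs)\,u_0(xgs)\,\eta_b(x)\,\operatorname{tr}\big(T_b\tau_b(x)\tau_b(g)\tau_b(s)\big).$$
Regard $Y=G\otimes X$, with coordinates $(s,x)$, as a bi-system in which $G$ acts on $x$ only. Put $H(s,x)=h(xs)$ and $\zeta_g(s,x)=u_0(xgs)$.

By (9), each entry of $1_S(b)\sigma_b(g)$ is a finite sum of products of an entry of $\tau_b(g)$ with a function of the form (2). The families $\xi_b$ that occur are bounded because $\|N_b\|>\varepsilon$. So these entries lie in $\mathcal O$, and $(\sigma_b)$ is regular. ∎

**Proposition 10.** *Let $u\in\mathcal U$ and let $v,w,w'$ be families. Put $u^\flat=\mathbb E(u|\mathcal S_R)$ and $v^\flat=\mathbb E(v|\mathcal S_L)$. Then*
$$\lambda(u,v,w,w')=\nu(u^\flat,v^\flat,w,w').$$

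*Proof.* Assume $|v|,|w|,|w'|\le1$.

*Step 1: replacing $u$ by $u^\flat$.* Choose $\tilde u\in\mathcal U$ with $\|u^\flat-\tilde u\|_2\le\varepsilon$. Put $r=u-\tilde u$, and take $r'$ from Lemma 9. Each $r'_b$ is an orthogonal projection of $r_b$, and $r'\in\mathcal S_R$. Hence
$$\|r'\|_2^2=\langle r,r'\rangle=\langle u^\flat-\tilde u,r'\rangle,$$
so $\|r'\|_2\le\varepsilon$. Lemma 8 gives $|\lambda(r-r',v,w,w')|\le\varepsilon$. It follows that $|\lambda(u-u^\flat,v,w,w')|\le3\varepsilon$ for every $\varepsilon>0$.

*Step 2: the identity $\lambda(u,v,w,w')=\nu(u,v^\flat,w,w')$ for $u\in\mathcal S_R$.* By density, we may take $u=u_0\eta a$. By Lemma 7(i) for $\nu$ and for $\lambda$, we may assume $u_0\in\mathcal R\vee K$. A further approximation reduces us to $u=\eta a$.

The family $q$ in (7) belongs to $\mathcal S_L$. So $\lambda(\eta a,v,w,w')=\lambda(\eta a,v^\flat,w,w')$. It remains to compare $\lambda$ and $\nu$ when the second argument lies in $\mathcal S_L$.

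By density, take that argument to be $v_0\theta a'$, with $v_0\in X$, $\theta_b\in\mathcal L$, and $a'_b=\operatorname{tr}(T'_b\tau_b)$ in $\mathcal A_0$. Then
$$J(b,c)=a_b(c)\int v_0(c^{-1}x)\,\theta_b(x)\,\operatorname{tr}\big(T'_b\tau_b(c)^*\tau_b(x)\big)\,p_b(x)\,dx.$$
Expanding the trace writes $J$ as a finite sum of products of elements of $\mathcal A_0$ with functions (2) having $H=1$. So $J\in\mathcal O$, and Lemma 3 gives $\mathsf M_b\mathsf M_cJ=\mathsf M_c\mathsf M_bJ$. By (7) and Lemma 7(ii), these are the values of $\lambda$ and $\nu$. ∎

## 7. Proof of Theorem 1

Identify sets with their indicators. For $R\subseteq G^2$, write $[R]=R^-R^+\in\Omega$. For finite sets $B,C,D\subseteq G$, define
$$\begin{aligned}
U&=\{(b,c):(B\cup\{b\})(C\cup\{c\})D\subseteq A\},\\
V&=\{(b,d):(B\cup\{b\})C(D\cup\{d\})\subseteq A\},\\
W&=\{(b,g):(B\cup\{b\})g\subseteq A\},
\end{aligned}$$
and put $\Theta=[U]\otimes[V]\otimes[W]\otimes[W]$. Call $(B,C,D)$ *good* if $\int\Theta\,d\nu>0$. A good triple has $U\ne\varnothing$, so it satisfies $BCD\subseteq A$.

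For the empty triple, $U=V=G^2$ and $W(b,g)=1_A(bg)$. It is good by (6) and Proposition 5.

We show that each set in a good triple can be enlarged while keeping the triple good. In each case, we prove that the new value of $\int\Theta\,d\nu$ has positive mean over the added element. Then infinitely many elements work, and we can choose a new one.

**Adding $c$ to $C$.** This multiplies $\Theta$ by $U(\cdot,c)\in P$ and by $[W](c\omega)$ in the second coordinate. Let $\rho$ be the conditional expectation of $\Theta$ onto that coordinate. By (5), the mean of the new value is
$$T^<(U^+,\rho,[W])=\nu\big(\mathbb E(U^+|\mathcal M),\rho,[W],1\big).$$
The integrand on the right is nonnegative. By (F3), it is positive almost everywhere on $\{\Theta=1\}$. So the mean is positive.

**Adding $d$ to $D$.** This multiplies $\Theta$ by $V(\cdot,d)\in P$ and by $[W](\omega d)$ in the first coordinate. Let $\rho$ be the conditional expectation of $\Theta$ onto that coordinate. The mean of the new value is
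$$T^>(\rho,V^+,[W])=\nu\big(\rho,\mathbb E(V^+|\mathcal M),1,[W]\big),$$
which is positive for the same reason.

**Adding $b$ to $B$.** This multiplies $\Theta$ by $U_b\otimes V_b\otimes W_b\otimes W_b$, where $U_b=U(b,\cdot)\in X$, and similarly for $V$ and $W$. Let $\rho$ be the conditional expectation of $\Theta$ onto the join of the four copies of $X$. We claim that the mean of the new value satisfies
$$\mathsf M_b\int\rho\cdot(U_b\otimes V_b\otimes W_b\otimes W_b)\,d\nu=\int\rho\cdot(U^\flat\otimes V^\flat\otimes W^-\otimes W^-)\,d\nu,\tag{10}$$
where $U^\flat=\mathbb E(U^-|\mathcal S_R)$ and $V^\flat=\mathbb E(V^-|\mathcal S_L)$.

We have
$$U(b,c)=1\big[(B\cup\{b\})CD\subseteq A\big]\cdot1\big[BcD\subseteq A\big]\cdot1\big[bcD\subseteq A\big].$$
This is a product of a function of $b$, a function of $c$, and a function of $bc$. So $\rho_1U^-\in\mathcal U$ for every $\rho_1\in X$.

Since $X\subseteq\mathcal S_R\cap\mathcal S_L$, Proposition 10 proves (10) with $\rho$ replaced by any product $\rho_1\otimes\rho_2\otimes\rho_3\otimes\rho_4$ of functions on $X$. Both sides are linear and $L^1(\nu)$-continuous in $\rho$, so (10) follows. By (F3), its right side is positive.

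Starting from the empty triple, enlarge $B$, $C$ and $D$ in turn. The three increasing unions are infinite, and their product lies in $A$. ∎

## 8. Proof of Theorem 2

Let $\Delta$ be the FC-centre. Thick sets have Banach density one, so condition 1 implies condition 2.

**Condition 3 implies condition 1.** If $A$ has positive Banach density, some left-invariant mean $m$ satisfies $m(A)>0$. Since $\Delta$ has finite index, $m(x^{-1}A\cap\Delta)>0$ for some $x\in G$.

The following observation is classical (cf. [P]). Given $t\in\Delta$ and $E\subseteq\Delta$, split $E$ into the finitely many sets $E_s=\{g\in E:gtg^{-1}=s\}$. Since $E_st=sE_s$, we get $m(Et)=m(E)$.

So the normalised restriction of $m$ to the infinite group $\Delta$ is two-sided invariant. Theorem 1 gives infinite $B,C,D$ with $(xB)CD\subseteq A$.

**Condition 2 implies condition 3.** Suppose $\Delta$ has infinite index. Exhaust $G$ by finite symmetric sets $F_1\subseteq F_2\subseteq\cdots$ containing the identity. Choose $g_n$ recursively so that

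- (a) $g_ntg_n^{-1}\notin F_n^2$ for all $t\in F_n\setminus\Delta$;
- (b) $g_n\notin F_n^2\,g_j\,F_n\Delta$ for all $j<n$.

These conditions exclude finitely many cosets of subgroups of infinite index, namely $\Delta$ and the centralisers of elements outside $\Delta$. By Neumann's lemma [N], finitely many such cosets never cover a group, so the choice is possible.

The set $A=\bigcup_nF_ng_n$ is thick. By (b), each coset of $\Delta$ meets at most one block $F_ng_n$, so it meets $A$ in a finite set.

Let $t\in F_N\setminus\Delta$. If $a\in F_ng_n$ and $at\in F_jg_j$, then $\max(n,j)<N$. This follows from (a) when $n=j$, and from (b) otherwise. Hence $A\cap At^{-1}$ is finite for every $t\notin\Delta$.

Now suppose $BC\subseteq A$ with $B$ infinite. For $c,c'\in C$ and $t=c^{-1}c'$, the infinite set $Bc$ lies in $A\cap At^{-1}$. So $t\in\Delta$. For any $b\in B$, it follows that $bC\subseteq A\cap bc\Delta$. Thus $C$ is finite, and condition 2 fails. ∎

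## References

[A] T. Austin, *On the norm convergence of non-conventional ergodic averages*, Ergodic Theory Dynam. Systems 30 (2010).

[AJS] E. Ackelsberg, A. Jamneshan, O. Shalom, *Unique ergodicity of systems of finite order and the density finite sums theorem in arbitrary abelian groups*, arXiv:2611.09333.

[DGJ+] M. Di Nasso, I. Goldbring, R. Jin, S. Leth, M. Lupini, K. Mahlburg, *On a sumset conjecture of Erdős*, arXiv:1307.0767.

[DL] M. Di Nasso, M. Lupini, *Nonstandard analysis and the sumset phenomenon in arbitrary amenable groups*, Illinois J. Math. 58 (2014).

[H] B. Host, *Ergodic seminorms for commuting transformations and applications*, Studia Math. 195 (2009).

[KMRR1] B. Kra, J. Moreira, F. K. Richter, D. Robertson, *Infinite sumsets in sets with positive density*, arXiv:2206.01786.

[KMRR2] B. Kra, J. Moreira, F. K. Richter, D. Robertson, *Problems on infinite sumset configurations in the integers and beyond*, arXiv:2311.06197.

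[LS] S. Li, Y. Su, *Solutions to several problems on infinite sumset configurations*, arXiv:2610.39637.

[MRR] J. Moreira, F. K. Richter, D. Robertson, *A proof of a sumset conjecture of Erdős*, Ann. of Math. 189 (2019).

[N] B. H. Neumann, *Groups covered by permutable subsets*, J. London Math. Soc. 29 (1954).

[P] A. L. T. Paterson, *Amenable groups for which every topological left invariant mean is invariant*, Pacific J. Math. 84 (1979).
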